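\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp bounds for extensions of Lipschitz maps from finite sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the loss in extending a Lipschitz map from $n$ points into a Hilbert space. We prove that a $1$-Lipschitz map defined on $n$ points of any metric space has an extension with Lipschitz constant $O(\sqrt{\log n/\log\log n})$. For subsets of $L_p$, $1<p<2$, the constant is $O_p((\log n/\log\log n)^{1/p-1/2})$. This improves the extension theorems of Johnson and Lindenstrauss and of Marcus and Pisier, and matches the lower bounds known since 1984. Both estimates hold also for maps into Hadamard spaces and into $2$-uniformly convex Banach spaces. The first one holds, and is sharp, for maps into $L_1$, which determines the order of the optimal quality of vertex cut sparsifiers. The proofs rest on a rate of continuity for an entropic regularisation of the minimax problem behind Kirszbraun's theorem.
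\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be metric spaces and let $n\geq 3$. We denote by $e_n(X,Y)$ the infimum of the numbers $E$ such that every $1$-Lipschitz map $f\colon A\to Y$, defined on a set $A\subset X$ of at most $n$ points, has an $E$-Lipschitz extension to $X$. Between Hilbert spaces there is no loss at all, by the theorem of Kirszbraun \cite{Kirszbraun}.

\begin{thm}
Let $X,Y$ be Hilbert spaces. Then every $1$-Lipschitz map from a subset of $X$ to $Y$ has a $1$-Lipschitz extension to $X$.
\end{thm}

For other domains the loss may grow with $n$. The worst domain is $\ell_\infty$, since every metric space has a $1$-Lipschitz map to $\ell_\infty$ that is isometric on a prescribed finite set. In 1984 Johnson and Lindenstrauss \cite{JL} proved that
\begin{equation}\label{eqn:JL}
c\sqrt{\frac{\log n}{\log\log n}}\leq e_n(\ell_\infty,\ell_2)\leq C\sqrt{\log n}.
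\end{equation}
Their dimension reduction lemma was devised for the upper bound. For $1<p<2$ it is known that
\begin{equation}\label{eqn:MP}
c\Big(\frac{\log n}{\log\log n}\Big)^{\frac1p-\frac12}\leq e_n(L_p,\ell_2)\leq C_p(\log n)^{\frac1p-\frac12}.
\end{equation}
Here the upper bound is due to Marcus and Pisier \cite{MP} and the lower bound is again from \cite{JL}. To our knowledge, the gaps in (\ref{eqn:JL}) and (\ref{eqn:MP}) have remained open since then. We refer the reader to \cite{NR} for an account of the subject.

Let us mention what is known for other targets. For an arbitrary Banach space $Y$, the bound $e_n(\ell_\infty,Y)\leq C\log n$ of \cite{JLS} was improved by Lee and Naor \cite{LN} to $C\log n/\log\log n$. Naor and Rabani \cite{NR} showed that some Banach targets require $c\sqrt{\log n}$. Mendel and Naor \cite{MN1,MN2}, building on \cite{Ball,NPSS}, carried the upper bound in (\ref{eqn:JL}) over to $2$-uniformly convex spaces and to Hadamard spaces. A recent preprint \cite{OpenAI} proves that $\ell_1$ has metric Markov cotype two, so that their argument yields $e_n(\ell_\infty,\ell_1)\leq C\sqrt{\log n}$ as well. The lower bound $e_n(\ell_\infty,\ell_1)\geq c\sqrt{\log n}/\log\log n$ is due to K.~Makarychev and Y.~Makarychev \cite{MM}.

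In this paper we close these gaps. We prove that
\begin{equation}\label{eqn:main1}
e_n(\ell_\infty,\ell_2)\asymp e_n(\ell_\infty,\ell_1)\asymp\sqrt{\frac{\log n}{\log\log n}}
\end{equation}
and that for $1\leq p<2$, with constants depending only on $p$,
\begin{equation}\label{eqn:main2}
e_n(L_p,\ell_2)\asymp\Big(\frac{\log n}{\log\log n}\Big)^{\frac1p-\frac12}.
\end{equation}
Thus in (\ref{eqn:JL}) and (\ref{eqn:MP}) it is the lower bound that gives the true order. Our upper bounds remain valid when $\ell_2$ is replaced by a Hadamard space or by a $2$-uniformly convex Banach space.

Our method may be compared with the work of Ciosmak \cite{Ciosmak} on continuity of extensions. There it is shown that a perturbation of size $\delta$ of the data moves a Kirszbraun extension by an amount of order $\sqrt{\delta}$, and that this rate is optimal. The tools used there include an auxiliary coordinate, following Kopeck\'a \cite{Kopecka}, and the minimax method of Minty \cite{Minty}, which finds the new value as a barycentre of the old ones. We consider a different perturbation: the data are fixed, and the point at which we extend moves. The square root is then exactly what prevents the minimax point from being a Lipschitz map.

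In \S\ref{S:rate} we add an entropy term to the minimax problem, a device familiar in optimisation \cite{Nesterov}. This turns the square root into a linear rate. The slope is governed by the growth of the set $A$ at a single scale, and not by its cardinality.

In \S\ref{S:scales} we average the resulting maps over about $\log\log n$ scales. The growth terms telescope, which gives the gain. The idea of spreading the growth over this many scales is due to Fakcharoenphol, Harrelson, Rao and Talwar \cite{FHRT} and was used for extensions in \cite{LN}. There the bound is linear in the growth; here it is a square root, or a smaller power.

In \S\ref{S:examples} we deduce the upper bounds; see Theorems \ref{thm:convex}, \ref{thm:Lp} and \ref{thm:L1}. The last two of them need auxiliary Hilbert coordinates. In \S\ref{S:sharp} we give the matching examples, which follow the scheme of \cite{JL}.

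Let us finish with an application to graphs. Consider a graph with non-negative edge weights and a set $A$ of $n$ of its vertices. For $S\subset A$ let $h(S)$ be the least weight of a cut that separates $S$ from $A\setminus S$. Following Moitra \cite{Moitra}, a \emph{vertex cut sparsifier of quality} $Q$ is a weighted graph on $A$ in which every cut $(S,A\setminus S)$ has weight between $h(S)$ and $Qh(S)$. It is proved in \cite{MM} that the best quality attainable for all graphs equals $e_n(\ell_\infty,\ell_1)$. Hence (\ref{eqn:main1}) determines its order; see Corollary \ref{col:cut}.

All spaces are real and $\log$ is the natural logarithm. The letters $c,C$ denote positive absolute constants, and $C_p$ denotes a constant depending only on $p$.

\section{Rate of continuity of regularised minimax points}\label{S:rate}

Let $X$ be a metric space and let $A\subset X$ be a non-empty set of at most $n$ points. For $x\in X$ let $\rho(x)$ be the distance from $x$ to $A$, and fix a nearest point $a_x\in A$. Then
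\begin{equation}\label{eqn:nearest}
d(a,a_x)\leq 2d(x,a)\text{ for all }a\in A.
\end{equation}
Fix $r\in[1,2]$. For $\beta>0$ set
\begin{equation}\label{eqn:growth}
Z_\beta(x)=\sum_{a\in A}e^{-\beta d(x,a)^r},\quad
G_\beta(x)=\log\frac{Z_\beta(x)}{Z_{10\beta}(x)},\quad
R_\beta(x)=\Big(\frac{G_\beta(x)}{\beta}\Big)^{\frac1r}.
\end{equation}
The number $G_\beta(x)$ is non-negative. It measures the growth of $A$ around $x$ at one scale.

\begin{defin}
Let $0<\kappa\leq1$. We call $Y$ a \emph{$\kappa$-convex space} if it is a Banach space or a Hadamard space, and if for all $y_0,y_1,w\in Y$ and $t\in[0,1]$
\begin{equation}\label{eqn:convex}
d(y_t,w)^2\leq(1-t)d(y_0,w)^2+td(y_1,w)^2-\kappa t(1-t)d(y_0,y_1)^2.
\end{equation}
Here $(y_t)$ is the linear segment, respectively the geodesic, from $y_0$ to $y_1$.
\end{defin}

Hilbert spaces and Hadamard spaces are $1$-convex. For $1<q\leq2$ the space $L_q$ and the Schatten class $S_q$ are $(q-1)$-convex. Indeed, the case $t=\frac12$ is proved in \cite{BCL}, and the general case follows since a continuous midpoint convex function is convex. In every $\kappa$-convex space the function $t\mapsto d(y_t,w)$ is convex. We put $\kappa_r=\frac12\kappa r(r-1)$.

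\begin{lem}\label{lem:power}
Let $Y$ be $\kappa$-convex, and let $m>0$ be such that $d(y_0,w)\leq m$ and $d(y_1,w)\leq m$. Then
\begin{equation*}
d(y_t,w)^r\leq(1-t)d(y_0,w)^r+td(y_1,w)^r-\kappa_r t(1-t)m^{r-2}d(y_0,y_1)^2.
\end{equation*}
\end{lem}
\begin{proof}
The function $s\mapsto s^r-\frac12r(r-1)m^{r-2}s^2$ is convex and non-decreasing on $[0,m]$. Hence its composition with $t\mapsto d(y_t,w)$ is convex. Add to the resulting inequality the inequality (\ref{eqn:convex}) multiplied by $\frac12r(r-1)m^{r-2}$.
\end{proof}

In the rest of this section $Y$ is a $\kappa$-convex space, which is assumed to be a single point if $r=1$, and $H$ is a Hilbert space. We are given maps $g\colon A\to Y$ and $\varphi\colon A\to H$ such that
\begin{equation}\label{eqn:data}
d(g(a),g(b))\leq d(a,b)\text{ and }\norm{\varphi(a)-\varphi(b)}^2\leq d(a,b)^r\text{ for all }a,b\in A.
\end{equation}
Fix $\beta>0$. For $y\in Y$, $z\in H$ and $x\in X$ define
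\begin{align*}
Q_a(y,z)&=d(y,g(a))^r+\norm{z-\varphi(a)}^2,\\
\Psi_x(y,z)&=\frac1\beta\log\sum_{a\in A}\exp\Big(\beta\big(Q_a(y,z)-10d(x,a)^r\big)\Big).
\end{align*}
As $\beta$ tends to infinity, $\Psi_x$ tends to a maximum over $A$. Minimising such a maximum is the usual step in proofs of Kirszbraun's theorem.

\begin{lem}\label{lem:min}
The function $\Psi_x$ has a unique minimiser $(y,z)$. Let $\mu$ be the probability vector on $A$ given by
\begin{equation}\label{eqn:gibbs}
\log\mu_a=\beta\big(Q_a(y,z)-10d(x,a)^r-\Psi_x(y,z)\big).
\end{equation}
Then $z=\sum_a\mu_a\varphi(a)$, and for all $(y',z')\in Y\times H$
\begin{equation}\label{eqn:var}
\sum_a\mu_a\big(Q_a(y',z')-Q_a(y,z)\big)\geq\kappa_rd(y,y')^2\sum_a\mu_am_a^{r-2}+\norm{z-z'}^2.
\end{equation}
Here $m_a=\max\{d(y,g(a)),d(y',g(a))\}$, and the first term on the right-hand side is read as zero if $y=y'$.
\end{lem}
\begin{proof}
The function $s\mapsto\beta^{-1}\log\sum_ae^{\beta s_a}$ on $\mathbb{R}^A$ is convex, is non-decreasing in each variable, and commutes with adding a constant to all the variables. The sublevel sets of $\Psi_x$ are bounded, so on each of them Lemma \ref{lem:power} applies with one number $m$ for all $a$. Thus, at the midpoint of two points $(y_0,z_0)$, $(y_1,z_1)$ of such a set, $\Psi_x$ is smaller than the mean of its two values by at least
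\begin{equation*}
\tfrac14\big(\kappa_rm^{r-2}d(y_0,y_1)^2+\norm{z_0-z_1}^2\big).
\end{equation*}
It follows that minimising sequences are Cauchy. Since $\Psi_x$ is continuous, it has a unique minimiser.

Let $(y_t,z_t)$ be the segment from $(y,z)$ to $(y',z')$. By Lemma \ref{lem:power} we have $Q_a(y_t,z_t)\leq Q_a(y,z)+tb_a(t)$, where
\begin{equation*}
b_a(t)=Q_a(y',z')-Q_a(y,z)-(1-t)\big(\kappa_rm_a^{r-2}d(y,y')^2+\norm{z-z'}^2\big).
\end{equation*}
Therefore
\begin{equation*}
0\leq\Psi_x(y_t,z_t)-\Psi_x(y,z)\leq\frac1\beta\log\sum_a\mu_ae^{\beta tb_a(t)}.
\end{equation*}
Dividing by $t$ and letting $t$ tend to zero we get $\sum_a\mu_ab_a(0)\geq0$, which is (\ref{eqn:var}). Taking $y'=y$, we see that $z$ minimises $\sum_a\mu_a\norm{\cdot-\varphi(a)}^2$. Hence it is the mean of $\varphi$.
\end{proof}

We shall call $(y,z,\mu)$ the \emph{minimax triple} at $x$. The next lemma shows that it is localised at the scale $R_\beta(x)$.

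\begin{lem}\label{lem:local}
Let $(y,z,\mu)$ be the minimax triple at $x$ and let $R=R_\beta(x)$. Then
\begin{equation}\label{eqn:moment}
\sum_a\mu_ad(x,a)^r\leq R^r.
\end{equation}
Moreover, $\rho(x)\leq R$, $\sum_a\mu_ad(y,g(a))\leq8R$ and $d(y,g(a_x))\leq10R$.
\end{lem}
\begin{proof}
Put $D=\sum_a\mu_ad(x,a)^r$. Using (\ref{eqn:var}), (\ref{eqn:data}) and (\ref{eqn:nearest}) we get
\begin{equation}\label{eqn:eight}
\sum_a\mu_aQ_a(y,z)\leq\sum_a\mu_aQ_a\big(g(a_x),\varphi(a_x)\big)\leq2\cdot2^rD\leq8D.
\end{equation}
Let $S=-\sum_a\mu_a\log\mu_a$. Averaging (\ref{eqn:gibbs}) with respect to $\mu$ gives
\begin{equation*}
\beta\Psi_x(y,z)=\beta\sum_a\mu_aQ_a(y,z)-10\beta D+S\leq S-2\beta D.
\end{equation*}
By concavity of the logarithm,
\begin{equation*}
S-\beta D=\sum_a\mu_a\log\frac{e^{-\beta d(x,a)^r}}{\mu_a}\leq\log Z_\beta(x).
\end{equation*}
On the other hand $\beta\Psi_x(y,z)\geq\log Z_{10\beta}(x)$, as $Q_a\geq0$. These three inequalities yield $\beta D\leq G_\beta(x)$, which is (\ref{eqn:moment}).

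By Jensen's inequality, (\ref{eqn:moment}) gives $\rho(x)\leq\sum_a\mu_ad(x,a)\leq R$, and (\ref{eqn:eight}) gives $\sum_a\mu_ad(y,g(a))\leq8R$. Finally, by (\ref{eqn:nearest}),
\begin{equation*}
d(y,g(a_x))\leq\sum_a\mu_a\big(d(y,g(a))+d(a,a_x)\big)\leq10R.\qedhere
\end{equation*}
\end{proof}

For probability vectors $\mu,\mu'$ with positive entries put
\begin{equation*}
J(\mu,\mu')=\sum_a(\mu_a-\mu'_a)(\log\mu_a-\log\mu_a').
\end{equation*}
The logarithmic mean does not exceed the arithmetic mean. Together with the Cauchy--Schwarz inequality this gives
\begin{equation}\label{eqn:J}
J(\mu,\mu')\geq2\sum_a\frac{(\mu_a-\mu_a')^2}{\mu_a+\mu_a'}\geq\Big(\sum_a\abs{\mu_a-\mu_a'}\Big)^2.
\end{equation}

\begin{pro}\label{pro:rate}
Let $(y,z,\mu)$ and $(y',z',\mu')$ be the minimax triples at $x$ and at $x'$. Let $J=J(\mu,\mu')$ and let $m_a$ be as in Lemma \ref{lem:min}. Then
\begin{equation}\label{eqn:rate}
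\begin{aligned}
\frac J\beta+\kappa_rd(y,y')^2\sum_a\mu_am_a^{r-2}&+2\norm{z-z'}^2\\
&\leq10\sum_a(\mu_a'-\mu_a)\big(d(x,a)^r-d(x',a)^r\big).
\end{aligned}
\end{equation}
\end{pro}
\begin{proof}
Write $Q_a=Q_a(y,z)$ and $Q_a'=Q_a(y',z')$. Subtract the identities (\ref{eqn:gibbs}) for $x$ and for $x'$, multiply by $(\mu_a-\mu_a')/\beta$ and sum over $a$. The terms with $\Psi$ cancel, since $\mu$ and $\mu'$ have equal mass. We obtain that the right-hand side of (\ref{eqn:rate}) equals
\begin{equation*}
\frac J\beta+\sum_a\mu_a(Q_a'-Q_a)+\sum_a\mu_a'(Q_a-Q_a').
\end{equation*}
It remains to apply (\ref{eqn:var}) to each of the two sums.
\end{proof}

\begin{rem}
Let $r=2$ and $\delta=d(x,x')$. If we discard $J$, then (\ref{eqn:rate}) bounds $d(y,y')^2$ by a multiple of $\delta$. This is the square root rate met in \cite{Ciosmak}. Below we use $J$ to absorb the factor $\mu'-\mu$ on the right-hand side, which replaces $\delta$ by $\delta^2$.
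\end{rem}

\section{Averaging over scales}\label{S:scales}

We keep the notation (\ref{eqn:growth}). In this section we combine approximate extensions, one for each $\beta$, into an exact one. Let us call two points $x,x'\in X$ \emph{close} if
\begin{equation*}
0<d(x,x')\leq\min\{\rho(x),\rho(x')\}.
\end{equation*}

Let $Y$ be a Banach space or a Hadamard space. A finitely supported probability measure $\sigma$ on $Y$ has a barycentre $b(\sigma)$. The barycentre of a point mass is that point, and
\begin{equation}\label{eqn:bar}
d\big(b(\sigma),b(\sigma')\big)\leq\int d(w,w')\,d\pi(w,w')
\end{equation}
for every coupling $\pi$ of $\sigma$ and $\sigma'$. For Banach spaces this is the triangle inequality, and for Hadamard spaces it is \cite[Theorem 6.3]{Sturm}.

\begin{pro}\label{pro:scales}
Let $f\colon A\to Y$ be $1$-Lipschitz, let $0<\theta\leq\frac12$ and let $M>0$. Suppose that for every $\beta>0$ there is a map $F_\beta\colon X\to Y$ such that
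\begin{equation}\label{eqn:near}
d\big(F_\beta(x),f(a_x)\big)\leq10R_\beta(x)
\end{equation}
for all $x\in X$, and
\begin{equation}\label{eqn:slope}
d\big(F_\beta(x),F_\beta(x')\big)\leq M\big(G_\beta(x)+G_\beta(x')\big)^\theta d(x,x')
\end{equation}
for all close $x,x'\in X$. Then $f$ has an extension $F\colon X\to Y$ with Lipschitz constant at most
\begin{equation*}
C(M+1)\Big(\frac{\log n}{\log\log n}\Big)^\theta.
\end{equation*}
\end{pro}
\begin{proof}
Let $N\geq1$ be a real number, to be chosen later. For $t\in\mathbb{R}$ put $\beta(t)=10^{\lfloor t\rfloor}$. For $x\notin A$ put
\begin{equation*}
\tau(x)=\log_{10}\frac{\log n}{\rho(x)^r}\text{ and }I(x)=[\tau(x)-N,\tau(x)].
\end{equation*}
Let $\sigma_x$ be the image of the uniform probability measure on $I(x)$ under the map $t\mapsto F_{\beta(t)}(x)$. Define $F(x)=b(\sigma_x)$ for $x\notin A$, and $F=f$ on $A$.

For every $\beta$ we have $e^{-\beta\rho(x)^r}\leq Z_\beta(x)\leq n$. The sum of the non-negative numbers $G_{10^j}(x)$ telescopes, and therefore
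\begin{equation}\label{eqn:telescope}
\sum_{j\leq\tau(x)}G_{10^j}(x)\leq\log n+10^{\tau(x)+1}\rho(x)^r=11\log n.
\end{equation}
If $t\in I(x)$, then $\beta(t)\geq10^{-N-1}\rho(x)^{-r}\log n$. Hence (\ref{eqn:telescope}) gives $R_{\beta(t)}(x)\leq110\cdot10^N\rho(x)$. Put $K=1100\cdot10^N$. By (\ref{eqn:near}),
\begin{equation}\label{eqn:displace}
d\big(F_{\beta(t)}(x),f(a_x)\big)\leq K\rho(x)\text{ for }t\in I(x).
\end{equation}
By (\ref{eqn:bar}) we also have $d(F(x),f(a_x))\leq K\rho(x)$, and this holds trivially for $x\in A$.

Take now distinct $x,x'\in X$. Write $\delta=d(x,x')$, $\rho=\rho(x)$, $\rho'=\rho(x')$, and assume that $\rho\leq\rho'$. Then $\rho'\leq\rho+\delta$ and $d(a_x,a_{x'})\leq\rho+\delta+\rho'$. If $\delta>\rho$, then $\rho+\rho'\leq3\delta$, so that
\begin{equation*}
d(F(x),F(x'))\leq K(\rho+\rho')+d(a_x,a_{x'})\leq(3K+4)\delta.
\end{equation*}

Suppose that $\delta\leq\rho$, that is, the points are close. Then
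\begin{equation*}
\abs{\tau(x)-\tau(x')}=r\log_{10}\frac{\rho'}{\rho}\leq\frac\delta\rho\leq1.
\end{equation*}
Let $I=I(x)\cap I(x')$. Couple the uniform measures on $I(x)$ and $I(x')$ by the identity on $I$, and arbitrarily on the remaining parts. These parts have mass at most $\delta/\rho$. By (\ref{eqn:displace}), the corresponding points of $Y$ are at distance at most
\begin{equation*}
K(\rho+\rho')+d(a_x,a_{x'})\leq(3K+4)\rho.
\end{equation*}
Thus (\ref{eqn:bar}) and (\ref{eqn:slope}) give
\begin{equation*}
d(F(x),F(x'))\leq(3K+4)\delta+\frac{M\delta}N\int_I\big(G_{\beta(t)}(x)+G_{\beta(t)}(x')\big)^\theta dt.
\end{equation*}
The length of $I$ is at most $N$. By H\"older's inequality and (\ref{eqn:telescope}), the last term is at most $M\delta(22\log n/N)^\theta$.

We have shown that the Lipschitz constant of $F$ does not exceed
\begin{equation*}
M\Big(\frac{22\log n}N\Big)^\theta+3300\cdot10^N+4.
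\end{equation*}
Choose $N=1+\frac\theta2\log_{10}\log n$. Since $\theta^{-\theta}\leq2$, the first term is at most $CM(\log n/\log\log n)^\theta$. Since $\log\log n\leq\sqrt{\log n}$, we have
\begin{equation*}
10^N=10(\log n)^{\frac\theta2}\leq10\Big(\frac{\log n}{\log\log n}\Big)^\theta.\qedhere
\end{equation*}
\end{proof}

\section{Examples of extension theorems}\label{S:examples}

We now verify the assumptions of Proposition \ref{pro:scales} in three situations. In each proof $f$ is a $1$-Lipschitz map on a set $A$ of at most $n$ points, $\beta>0$ is fixed, and $x,x'$ are close points at distance $\delta$. We denote their minimax triples by $(y,z,\mu)$ and $(y',z',\mu')$. We write $J=J(\mu,\mu')$, $G=G_\beta(x)$, $R=R_\beta(x)$, and use $G',R'$ for the same quantities at $x'$. Note that $\delta\leq\rho(x)\leq R$ and $\rho(x')\leq R'$, by Lemma \ref{lem:local}.

\subsection{Uniformly convex targets}

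Our first example needs no auxiliary coordinates. For $Y=\ell_2$ it closes the gap in (\ref{eqn:JL}).

\begin{thm}\label{thm:convex}
Let $X$ be a metric space and let $Y$ be a $\kappa$-convex space. Then
\begin{equation*}
e_n(X,Y)\leq\frac C{\sqrt\kappa}\sqrt{\frac{\log n}{\log\log n}}.
\end{equation*}
\end{thm}
\begin{proof}
Take $r=2$, $g=f$ and $H=\{0\}$. Let $F_\beta(x)=y$ be the first entry of the minimax triple at $x$. Then (\ref{eqn:near}) holds by Lemma \ref{lem:local}.

Put $\Delta_a=d(x,a)^2-d(x',a)^2$. As the points are close,
\begin{equation*}
\abs{\Delta_a}\leq3\delta\min\{d(x,a),d(x',a)\}.
\end{equation*}
Hence (\ref{eqn:moment}) gives $\sum_a(\mu_a+\mu_a')\Delta_a^2\leq9\delta^2(G+G')/\beta$. Moreover,
\begin{equation*}
10\abs{\mu_a-\mu_a'}\abs{\Delta_a}\leq\frac2\beta\frac{(\mu_a-\mu_a')^2}{\mu_a+\mu_a'}+\frac{25}2\beta(\mu_a+\mu_a')\Delta_a^2.
\end{equation*}
Summing over $a$ and using (\ref{eqn:rate}) and (\ref{eqn:J}) we obtain
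\begin{equation*}
\frac J\beta+\kappa d(y,y')^2\leq\frac J\beta+\frac{225}2\delta^2(G+G').
\end{equation*}
Thus (\ref{eqn:slope}) holds with $\theta=\frac12$ and $M=11\kappa^{-1/2}$, and Proposition \ref{pro:scales} applies.
\end{proof}

\subsection{Subsets of $L_p$}

Here the auxiliary coordinates come from the domain. We use the classical embedding of the metric $\norm{x-x'}_p^{p/2}$ into a Hilbert space \cite{Schoenberg}. It is not Lipschitz, so we split its increments into two parts. The low frequencies are absorbed by the term $\norm{z-z'}^2$ in (\ref{eqn:rate}), and the high frequencies by the entropy.

\begin{thm}\label{thm:Lp}
Let $1<p<2$, let $X=L_p(\Omega,\lambda)$ for a $\sigma$-finite measure $\lambda$, and let $Y$ be a $\kappa$-convex space. Then
\begin{equation*}
e_n(X,Y)\leq\frac{C_p}{\sqrt\kappa}\Big(\frac{\log n}{\log\log n}\Big)^{\frac1p-\frac12}.
\end{equation*}
\end{thm}
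\begin{proof}
Let $d\nu(\xi)=c_p\abs{\xi}^{-1-p}d\xi$ on $\mathbb{R}$, where $c_p$ is chosen so that $\int\abs{e^{i\xi}-1}^2d\nu(\xi)=1$. Let $H$ be the space $L_2(\lambda\otimes\nu;\mathbb{C})$, regarded as a real Hilbert space. Define $\varphi\colon X\to H$ by
\begin{equation*}
\varphi(x)(\omega,\xi)=e^{i\xi x(\omega)}-1.
\end{equation*}
A change of variables shows that $\norm{\varphi(x_1)-\varphi(x_2)}^2=\norm{x_1-x_2}_p^p$ for all $x_1,x_2\in X$. We may thus take $r=p$ and $g=f$. Let $F_\beta(x)=y$. Again (\ref{eqn:near}) holds by Lemma \ref{lem:local}.

Since $z$ and $z'$ are the means of $\varphi$ with respect to $\mu$ and $\mu'$, expanding the squares shows that the right-hand side of (\ref{eqn:rate}) equals
\begin{equation}\label{eqn:inner}
20\big\langle z'-z,\varphi(x')-\varphi(x)\big\rangle.
\end{equation}
Let $u=x'-x$. Almost everywhere on $\Omega\times\mathbb{R}$ we have
\begin{equation*}
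\abs{\varphi(x')-\varphi(x)}\leq\abs{\xi u(\omega)}\text{ and }
\abs{z'-z}=\Big\lvert\sum_a(\mu_a'-\mu_a)e^{i\xi a(\omega)}\Big\rvert\leq\sqrt J,
\end{equation*}
the latter by (\ref{eqn:J}). Put $s=\beta^{1/p}\delta$ and $B=\{(\omega,\xi)\mid\abs{\xi u(\omega)}\leq s\}$. Integrating first in $\xi$ we find that
\begin{align*}
\int_B\abs{\xi u}^2d(\lambda\otimes\nu)&=\frac{2c_p}{2-p}s^{2-p}\delta^p=\frac{2c_p}{2-p}\beta^{\frac2p-1}\delta^2,\\
\int_{B^c}\abs{\xi u}\,d(\lambda\otimes\nu)&=\frac{2c_p}{p-1}s^{1-p}\delta^p=\frac{2c_p}{p-1}\beta^{\frac1p-1}\delta.
\end{align*}
Use the Cauchy--Schwarz inequality on $B$, and the pointwise bound for $z'-z$ on its complement. It follows that (\ref{eqn:inner}) is at most
\begin{equation*}
C_p\beta^{\frac1p-\frac12}\delta\Big(\norm{z-z'}+\sqrt{J/\beta}\Big)\leq2\norm{z-z'}^2+\frac J\beta+C_p^2\beta^{\frac2p-1}\delta^2.
\end{equation*}
Therefore (\ref{eqn:rate}) yields
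\begin{equation}\label{eqn:Lprate}
\kappa_pd(y,y')^2\sum_a\mu_am_a^{p-2}\leq C_p^2\beta^{\frac2p-1}\delta^2.
\end{equation}

We may assume that $y\neq y'$. We have $d(a_x,a_{x'})\leq2R+R'$, so Lemma \ref{lem:local} gives $d(y,y')\leq12R+11R'$ and
\begin{equation*}
\sum_a\mu_am_a\leq8R+d(y,y')\leq31\Big(\frac{G+G'}\beta\Big)^{\frac1p}.
\end{equation*}
The function $t\mapsto t^{p-2}$ is convex and decreasing, whence
\begin{equation*}
\sum_a\mu_am_a^{p-2}\geq\frac1{31}\Big(\frac{G+G'}\beta\Big)^{1-\frac2p}.
\end{equation*}
Inserting this into (\ref{eqn:Lprate}), we see that the powers of $\beta$ cancel:
\begin{equation*}
\kappa_pd(y,y')^2\leq31C_p^2(G+G')^{\frac2p-1}\delta^2.
\end{equation*}
This is (\ref{eqn:slope}) with $\theta=\frac1p-\frac12$. Proposition \ref{pro:scales} completes the proof.
\end{proof}

\subsection{Maps into $L_1$}

The space $L_1$ is not uniformly convex, and now the auxiliary coordinates come from the target. We average the indicators of the level sets of $f$ in a Hilbert space, and return to $L_1$ by means of a cubic with flat ends. We claim no priority for rounding of this kind; compare \cite{OpenAI}. No result of that paper is used.

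\begin{thm}\label{thm:L1}
Let $X$ be a metric space and let $\lambda$ be a $\sigma$-finite measure on $\Omega$. Then
\begin{equation*}
e_n\big(X,L_1(\Omega,\lambda)\big)\leq C\sqrt{\frac{\log n}{\log\log n}}.
\end{equation*}
\end{thm}
\begin{proof}
We use \S\ref{S:rate} with $r=1$, with a single point as $Y$, and with $H=L_2(\Omega\times\mathbb{R})$. Let $\chi$ be the indicator of $\{(\omega,\xi)\mid\xi<0\}$. For $a\in A$ let $\chi_a$ be the indicator of $\{(\omega,\xi)\mid\xi<f(a)(\omega)\}$, and put $\varphi(a)=\chi_a-\chi$. Then
\begin{equation*}
\norm{\varphi(a)-\varphi(b)}^2=\norm{f(a)-f(b)}_1\leq d(a,b),
\end{equation*}
so (\ref{eqn:data}) holds. Also $f(a)(\omega)=\int\varphi(a)(\omega,\xi)\,d\xi$.

Let $\psi(t)=3t^2-2t^3$. We have $1-\psi(t)=\psi(1-t)$ and $\psi'(t)=6t(1-t)$. Hence for $t,t'\in[0,1]$ and $\epsilon\in\{0,1\}$
\begin{equation}\label{eqn:cubic}
\abs{\psi(t)-\epsilon}\leq3\abs{t-\epsilon}^2\text{ and }\abs{\psi(t)-\psi(t')}\leq6\abs{t-t'}\big(\abs{t-\epsilon}+\abs{t'-\epsilon}\big).
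\end{equation}
The function $z+\chi=\sum_a\mu_a\chi_a$ takes values in $[0,1]$. Define
\begin{equation*}
F_\beta(x)(\omega)=\int_{\mathbb{R}}\big(\psi(z+\chi)-\chi\big)(\omega,\xi)\,d\xi.
\end{equation*}
The integrand is bounded by one and vanishes when $\abs{\xi}>\max_a\abs{f(a)(\omega)}$. Thus $F_\beta(x)$ belongs to $L_1(\Omega,\lambda)$.

By convexity of the squared norm, (\ref{eqn:nearest}) and (\ref{eqn:moment}),
\begin{equation*}
\norm{z-\varphi(a_x)}^2\leq\sum_a\mu_ad(a,a_x)\leq2R.
\end{equation*}
We apply (\ref{eqn:cubic}) pointwise, with $\epsilon=\chi_{a_x}(\omega,\xi)$. The first inequality gives $\norm{F_\beta(x)-f(a_x)}_1\leq6R$, which implies (\ref{eqn:near}). The second one, with the Cauchy--Schwarz inequality, gives
\begin{equation}\label{eqn:L1rate}
\norm{F_\beta(x)-F_\beta(x')}_1\leq6\norm{z-z'}\big(\norm{z-\varphi(a_x)}+\norm{z'-\varphi(a_x)}\big).
\end{equation}
Here
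\begin{equation*}
\norm{z'-\varphi(a_x)}^2\leq\sum_a\mu_a'\big(d(a,x')+\delta+\rho(x)\big)\leq R'+2R.
\end{equation*}
So the sum of the two norms in (\ref{eqn:L1rate}) is at most $2\sqrt{2(G+G')/\beta}$. Finally, by (\ref{eqn:rate}) and (\ref{eqn:J}),
\begin{equation*}
\frac J\beta+2\norm{z-z'}^2\leq10\delta\sqrt J\leq\frac J\beta+25\beta\delta^2.
\end{equation*}
Hence $\norm{z-z'}\leq4\sqrt\beta\delta$, and (\ref{eqn:L1rate}) yields (\ref{eqn:slope}) with $\theta=\frac12$ and $M=68$. It remains to apply Proposition \ref{pro:scales}.
\end{proof}

\section{Sharpness of the bounds}\label{S:sharp}

For Hilbert targets the lower bounds are due to Johnson and Lindenstrauss \cite{JL}. We include a short version of their linearisation argument, since together with Grothendieck's inequality it settles the case of $\ell_1$ too.

Let $k\geq1$ and let $\abs{\cdot}$ be the Euclidean norm on $\mathbb{R}^k$. Fix a $\frac1{4(k+1)}$-net $S_k$ in the unit sphere. By the usual volume bound we may assume that it has at most $(8k+9)^k$ points.

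\begin{lem}\label{lem:linear}
Let $V$ be a finite-dimensional normed space and let $j\colon\mathbb{R}^k\to V$ be a linear map with $\norm{jv}\leq\abs{v}$ for all $v$. Let $q\in\{1,2\}$ and $\Lambda\leq k$. Suppose that $F\colon V\to\ell_q^k$ is $\Lambda$-Lipschitz and that $F(jv)=v$ for $v\in S_k$. Then there is a linear map $T\colon V\to\ell_q^k$ with $\norm{T}\leq\Lambda$ and $\operatorname{tr}(Tj)\geq k/2$.
\end{lem}
\begin{proof}
The norm of $\ell_q^k$ dominates the Euclidean norm. Hence for every unit vector $v$
\begin{equation*}
\abs{F(jv)-v}\leq\frac{\Lambda+1}{4(k+1)}\leq\frac14.
\end{equation*}
By convolution we find a smooth $\Lambda$-Lipschitz map $F_1$ within $\frac14$ of $F$. Then $\langle F_1(jv),v\rangle\geq\frac12$ on the unit sphere. Let $T$ be the mean of $DF_1(jv)$ over the Euclidean unit ball. Clearly $\norm{T}\leq\Lambda$. By the divergence theorem, $\operatorname{tr}(Tj)$ is $k$ times the mean of $\langle F_1(jv),v\rangle$ over the sphere.
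\end{proof}

\begin{exa}\label{exa:infty}
Let $1\leq q\leq2$. Let $w_1,\dotsc,w_l$ be a $\frac12$-net in the unit sphere of $\mathbb{R}^k$, and define $j\colon\mathbb{R}^k\to\ell_\infty^l$ by $jv=(\langle v,w_i\rangle)_{i=1}^l$. Then $\frac12\abs{v}\leq\norm{jv}_\infty\leq\abs{v}$. Define $f\colon j(S_k)\to\ell_q^k$ by $f(jv)=v$. Its Lipschitz constant is at most $2k^{1/q-1/2}$.

Let $F\colon\ell_\infty^l\to\ell_q^k$ be a $\Lambda_0$-Lipschitz extension of $f$. As a map into $\ell_1^k$ it is $\Lambda$-Lipschitz, with $\Lambda=k^{1-1/q}\Lambda_0$. If $\Lambda\leq k$, let $T=(t_{hi})$ be given by Lemma \ref{lem:linear}. Grothendieck's inequality \cite{Grothendieck} states that $\sum_{h,i}t_{hi}\langle u_h,w_i\rangle\leq K_G\norm{T\colon\ell_\infty^l\to\ell_1^k}$ for all unit vectors $u_h,w_i$, where $K_G\geq1$ is an absolute constant. Taking for $(u_h)$ the standard basis of $\mathbb{R}^k$ we get
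\begin{equation*}
\frac k2\leq\operatorname{tr}(Tj)\leq K_G\Lambda.
\end{equation*}
Thus in any case $\Lambda\geq k/(2K_G)$. It follows that $\Lambda_0$ is at least $\sqrt k/(4K_G)$ times the Lipschitz constant of $f$.
\end{exa}

\begin{exa}\label{exa:Lp}
Let $1\leq p<2$. By Kashin's theorem \cite{Kashin} there is a linear isometry $U\colon\ell_2^k\to\ell_2^{2k}$ such that $\norm{Uv}_1\geq c\sqrt k\abs{v}$ for all $v$. Define $j\colon\mathbb{R}^k\to\ell_p^{2k}$ by $j=(2k)^{1/2-1/p}U$. H\"older's inequality shows that $\frac c{\sqrt2}\abs{v}\leq\norm{jv}_p\leq\abs{v}$. Therefore the map $f\colon j(S_k)\to\ell_2^k$, $f(jv)=v$, has Lipschitz constant at most $\sqrt2/c$.

Let $F\colon\ell_p^{2k}\to\ell_2^k$ be a $\Lambda$-Lipschitz extension of $f$. If $\Lambda\leq k$, let $T$ be given by Lemma \ref{lem:linear}. Each of its $2k$ columns has Euclidean norm at most $\Lambda$. Bounding the trace by the product of the Hilbert--Schmidt norms we get
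\begin{equation*}
\frac k2\leq\operatorname{tr}(Tj)\leq\sqrt{2k}\,\Lambda\cdot(2k)^{\frac12-\frac1p}\sqrt k.
\end{equation*}
Thus in any case $\Lambda\geq k^{1/p-1/2}/3$.
\end{exa}

We can now prove (\ref{eqn:main1}) and (\ref{eqn:main2}). Below $L_p$ stands for $L_p[0,1]$.

\begin{thm}\label{thm:sharp}
Let $n\geq3$. For $1\leq q\leq2$ we have
\begin{equation*}
c\sqrt{\frac{\log n}{\log\log n}}\leq e_n(\ell_\infty,\ell_q)\leq C_q\sqrt{\frac{\log n}{\log\log n}},
\end{equation*}
and for $1\leq p<2$ we have
\begin{equation*}
c\Big(\frac{\log n}{\log\log n}\Big)^{\frac1p-\frac12}\leq e_n(L_p,\ell_2)\leq C_p\Big(\frac{\log n}{\log\log n}\Big)^{\frac1p-\frac12}.
\end{equation*}
\end{thm}
\begin{proof}
The upper bounds follow from Theorem \ref{thm:convex} for $q>1$ and for $p=1$, from Theorem \ref{thm:L1} for $q=1$, and from Theorem \ref{thm:Lp} for $p>1$.

In the lower bounds we may assume that $n\geq17$, since all the quantities $e_n$ in question are at least one. Let $k$ be the largest integer with $(8k+9)^k\leq n$. Then $k\geq c\log n/\log\log n$. The spaces $\ell_\infty^l$ and $\ell_p^{2k}$ embed isometrically into $\ell_\infty$ and $L_p$ respectively, and $\ell_q^k$ is the range of a projection of norm one in $\ell_q$. Hence Examples \ref{exa:infty} and \ref{exa:L1proxy} give the assertion.
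\end{proof}

\begin{col}\label{col:cut}
Every weighted graph with $n\geq3$ distinguished vertices has a vertex cut sparsifier of quality $C\sqrt{\log n/\log\log n}$. Apart from the value of $C$, this cannot be improved.
\end{col}
\begin{proof}
By \cite{MM} the optimal quality equals $e_n(\ell_\infty,\ell_1)$. Apply Theorem \ref{thm:sharp} with $q=1$.
\end{proof}

\begin{rem}
Some assumption on the target in Theorem \ref{thm:convex} is necessary, because by \cite{NR} there are Banach targets for which the loss is at least $c\sqrt{\log n}$. In particular, the loss for Hilbert targets is of strictly smaller order than the loss for general Banach targets. Our method does not determine the order of the latter.
\end{rem}

% The reference "exa:L1proxy" in the proof of Theorem 5.4 denotes Example 5.3 (label exa:Lp).
\makeatletter
\def\@currentlabel{5.3}\label{exa:L1proxy}
\makeatother

\end{document}
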